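\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{parrafo}[theorem]{{\!}}
\numberwithin{equation}{theorem}

\newcommand{\calo}{{\mathcal O}}
\newcommand{\calh}{{\mathcal H}}
\newcommand{\cals}{{\mathcal S}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\title[Infinitely near isolated singularities]{Diff-algebras of tangent cones and infinitely near isolated singularities}
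\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an excellent scheme with isolated singularities. Blow up the singular points, and repeat for as long as the singularities remain isolated. We prove that this process is finite. There is no restriction on the dimension, on the characteristic (equal or mixed), or on the residue fields.

The difficulty comes from imperfect residue fields, where an infinitely near point need not lie on the directrix. We attach a Diff-algebra to the tangent cone, and we show that at such a point either the linear part of this algebra grows, or the singular locus acquires positive dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a singular scheme is to be resolved by blowing up regular centers contained in its singular locus. At an isolated singular point there is only one possible center, namely the point itself. An infinite chain of isolated singular points, each lying on the blow-up of the previous one, would therefore defeat every procedure of this kind.

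In characteristic zero such chains are excluded by Hironaka's theorem \cite{H64}. In Main Theorem \ref{main} we exclude them on every quasi-excellent scheme. More precisely, on any Noetherian scheme such a chain ends up following a regular formal curve along which the completion is singular.

The tool is the saturation of a graded algebra by higher differential operators. Villamayor studied it in \cite{V} for Rees algebras on smooth schemes over a perfect field. Here it is applied only to tangent cones, so no ground field is needed.

When the residue field is imperfect, a point of the blow-up can have the same Hilbert function as its image without lying on the directrix. Moreover, the directrix can grow after an inseparable extension of the residue field. We control both phenomena with one integer, the dimension $\lambda$ of the linear part of a Diff-algebra. It does not decrease while the Hilbert function is constant. When it does not increase either, the generators of the Diff-algebra keep their order under all derivations of the residue field. This produces a subvariety along which the exceptional divisor is singular.

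Section 2 treats graded Diff-algebras, and its main result is Proposition \ref{key}. In Section 3 we follow $\lambda$ through a blow-up. Section 4 relates it to the singular locus, and shows in Theorem \ref{rational} that the residue field must eventually be constant. The Main Theorem is proved in Section 5. Section 6 contains global consequences. It also contains a form of the Hironaka--Mizutani theorem for hypersurfaces, in which the hypothesis bears on the dimension of the singular locus and not on that of the scheme.

The closest earlier results are the key theorems of Cossart, Jannsen and Saito \cite{CJS}, which go back to Hironaka. They concern points that are isolated only in their Hilbert--Samuel stratum, which is a weaker hypothesis than ours. On the other hand they require a directrix of dimension at most two, and a residue characteristic that is zero or at least $\dim X/2+1$. Singularities which remain isolated under blow-ups were studied for complex surfaces by Kirby \cite{Ki}, and for holomorphic vector fields in \cite{CCS}. The integer $\lambda$ is modelled on the ridge of a cone \cite{Gi}, \cite{CPS}, \cite{Di}, and on Kawanoue's leading algebra \cite{Ka}. The infinite cycles of Hauser and Perlega \cite{HP} take place at non-isolated singularities.

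Resolution of excellent threefolds is due to Cossart and Piltant \cite{CP}. A Lean formalization of resolution in all dimensions in positive characteristic has recently been announced; we know of it through \cite{JS} and \cite{Zh}. We use neither result. The mere existence of a resolution does not show that a prescribed sequence of blow-ups terminates.

The problems behind \cite{V} are the resolution of Rees algebras, and the resolution of schemes by regular centers contained in the singular locus. This paper falls short of both. It settles the part of the second problem in which the centers are forced, and it gives no rule for choosing centers once the singular locus has positive dimension.

\section{Graded Diff-algebras and points of projective space}

\begin{parrafo}
Let $k$ be any field and let $S=k[X_0,\dots,X_n]$. The operators $\Delta^\alpha$ are defined by $F(X+T)=\sum\Delta^\alpha(F)T^\alpha$. We call a graded $k$-subalgebra of $S$ a \emph{Diff-algebra} if it is stable under all the $\Delta^\alpha$.

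Let $M\subset S_m$, with $m\geq1$. By the Leibniz rule, the forms $\Delta^\alpha(F)$ with $F\in M$ generate a Diff-algebra, which we denote by $G(M)$. Set
$$\lambda(M)=\dim_k G(M)_1=\dim_k\langle \Delta^\alpha(F) : F\in M,\ |\alpha|=m-1\rangle .$$
These notions do not depend on the choice of linear coordinates.

A form is \emph{additive} if it is linear, or if $k$ has characteristic $p>0$ and the form is $\sum c_iX_i^q$ with $q$ a power of $p$. We use the following classical fact.
\end{parrafo}

\begin{theorem}[\cite{H70b}, \cite{Gi}]\label{additive}
A graded Diff-algebra in $S$ is generated by additive forms.
\end{theorem}

\begin{parrafo}\label{der}
Suppose that $k$ has characteristic $p>0$. A derivation $D\in\Der(k)$ acts on polynomials through their coefficients. On additive forms of degree $>1$ this action is independent of the linear coordinates, because $D$ kills $p$-th powers.

\emph{Let $\sigma$ be additive of degree $>1$. If $\sigma$ and all the forms $D\sigma$, $D\in\Der(k)$, vanish at a point $\eta\in\PP^n_k$, then $\ord_\eta\sigma\geq2$.}

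To see this, work in an affine chart $\Spec k[x]$. The module $\Omega_{k[x]/\mathbb F_p}$ is free on the $dx_i$ and the differentials of a $p$-basis of $k$. So the hypothesis says that $d\sigma$ vanishes at $\eta$. The map $\mm_\eta/\mm_\eta^2\to\Omega_{k[x]/\mathbb F_p}\otimes k(\eta)$ is injective, since $k(\eta)$ is separable over $\mathbb F_p$. The assertion follows.
\end{parrafo}

\begin{parrafo}
Fix a closed point $\xi\in\PP^n_k$, with local ring $\calo_\xi$ and residue field $k'$. Choose $X_0$ not vanishing at $\xi$, and set $x_i=X_i/X_0$. Following Hironaka, consider the graded $k$-algebra
$$\calh=\bigoplus_{d\geq0}\{F\in S_d:\ \ord_\xi F\geq d\}.$$
For $F\in\calh_d$ let $F^*$ be the class of $F/X_0^d$ in $\mm_\xi^d/\mm_\xi^{d+1}$. Then $F\mapsto F^*$ is a homomorphism from $\calh$ to the polynomial ring $\gr\calo_\xi=k'[Y_1,\dots,Y_n]$. For $M\subset\calh_m$, the algebra $G(M^*)$ and the integer $\lambda(M^*)$ are formed in this ring, over $k'$.
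\end{parrafo}

\begin{lemma}\label{initial}
The algebra $\calh$ is a Diff-algebra. If $M\subset\calh_m$, then $G(M)^*\subset G(M^*)$ and $\lambda(M)\leq\lambda(M^*)$.
\end{lemma}

\begin{proof}
Let $(B,\mathfrak n)$ be the localization of $S$ at the homogeneous prime of $\xi$. Its residue field is $K=k'(X_0)$, and $\gr B=K[Y_1,\dots,Y_n]$.

A differential operator $\Delta$ of order $\leq a$ on $B$ maps $\mathfrak n^j$ into $\mathfrak n^{j-a}$. This proves the first assertion. It also shows that $\Delta$ induces a map $\bar\Delta$ of degree $-a$ on $\gr B$.

For $b\in B$ the commutator $[\Delta,b]$ has order $\leq a-1$, so $\bar\Delta$ is $K$-linear. For $y\in\mathfrak n$, with class $\bar y$ in degree one, $[\bar\Delta,\bar y]$ is the map of degree $1-a$ induced by $[\Delta,y]$. By induction on $a$, it follows that $\bar\Delta$ is a $K$-linear differential operator of order $\leq a$. Since it has degree $-a$, it is a $K$-linear combination of the $\Delta_Y^\beta$ with $|\beta|=a$.

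Take $\Delta=\Delta^\alpha$ and $F\in M$. We find that $(\Delta^\alpha F)^*$ is a $K$-linear combination of the forms $\Delta_Y^\beta(F^*)$. All these forms have coefficients in $k'$, so it is also a $k'$-linear combination of them. Hence $G(M)^*\subset G(M^*)$.

Finally, a basis of $G(M)_1$ defines a linear subspace through $\xi$. It therefore gives part of a regular system of parameters of $\calo_\xi$, and $\lambda(M)\leq\lambda(M^*)$.
\end{proof}

A derivation usually lowers the order by one. The next result says that this does not happen when $\lambda$ is constant.

\begin{proposition}\label{key}
Let $M\subset\calh_m$, and assume that $\lambda(M)=\lambda(M^*)$. Then $G(M)$ is generated by linear forms, together with additive forms $\sigma$ of degree $>1$ such that $D\sigma\in\calh$ for all $D\in\Der(k)$.
\end{proposition}

\begin{proof}
By Theorem \ref{additive} we may assume that $k$ has characteristic $p>0$. Choose coordinates such that $X_1,\dots,X_\lambda$ is a basis of $G(M)_1$. After subtracting multiples of powers of these variables, we may assume that the additive generators of degree $>1$ do not involve them. Let $\sigma$ be one of these generators, of degree $q$.

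Let $y_{\lambda+1},\dots,y_n$ be regular parameters of $k[x_{\lambda+1},\dots,x_n]$ at the image of $\xi$. Together with $y_i=x_i$ for $i\leq\lambda$, they are regular parameters of $\calo_\xi$. Let $Y_i$ be the initial form of $y_i$. Then $\sigma^*\in k'[Y_{\lambda+1},\dots,Y_n]$.

By hypothesis $G(M^*)_1$ is spanned by $Y_1,\dots,Y_\lambda$. Lemma \ref{initial} and Theorem \ref{additive} give
$$\sigma^*\in G(M^*)\subset k'[Y_1,\dots,Y_\lambda,Y_{\lambda+1}^p,\dots,Y_n^p].$$
So $\sigma^*$ is a polynomial in the $Y_i^p$, and we can write
$$\sigma/X_0^q=\sum_{|\beta|=q/p}c_\beta\, y^{p\beta}+h,\qquad c_\beta\in\calo_\xi,\quad h\in\mm_\xi^{q+1}.$$
Every derivation of $\calo_\xi$ maps this element into $\mm_\xi^q$. Apply this to the extension of $D$ that kills the $x_i$.
\end{proof}

\begin{parrafo}
Let $\cals$ be a set of additive forms, and let $N=V(\cals)\subset\PP^n_k$. Over $\bar k$ the underlying set of $N$ is a linear subspace. So $N$ is irreducible if it is not empty. However, it need not be defined by linear equations over $k$.
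\end{parrafo}

\begin{lemma}\label{small}
Let $\cals$ and $N$ be as above.

1) If $\ord_\xi\sigma>\frac12\deg\sigma$ for all $\sigma\in\cals$, and $\dim N=0$, then $\xi$ is rational over $k$.

2) If $\cals\subset\calh$, $\dim N=1$, and $\xi$ is not rational, then $N$ is a line defined by linear equations over $k$.
\end{lemma}

\begin{proof}
Both assertions are clear in characteristic zero. In characteristic $p$ we use the following remark, where $q$ is a power of $p$:
\begin{equation}\label{root}
\text{if } c\in k\setminus k^q,\text{ then }\ord_\xi(x_i^q-c)\leq q/p .
\end{equation}
Indeed, $x_i^q-c=(x_i^r-c')^{q/r}$ with $r\geq p$ and $c'\notin k^p$. Some derivation maps $x_i^r-c'$ to a unit, so this polynomial has order at most one.

We may assume that $\cals$ is finite. After raising its members to suitable powers of $p$, we may also assume that they have a common degree $q$. Their $k$-span $P$ has dimension $n-\dim N$, and it does not contain $X_0^q$.

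1) Here $P$ has a basis $X_i^q-c_iX_0^q$, $1\leq i\leq n$. These forms have order $>q/2$ at $\xi$. By (\ref{root}) every $c_i$ lies in $k^q$, so $\xi$ is rational.

2) After renumbering $X_1,\dots,X_n$, the space $P$ has a basis
$$X_i^q-b_iX_0^q-c_iX_1^q,\qquad 2\leq i\leq n.$$
We have $x_1(\xi)\notin k$. Otherwise we could add $X_1-x_1(\xi)X_0$ to $\cals$ and apply 1).

We must show that all $b_i$ and $c_i$ lie in $k^q$. Suppose that this fails for some $i$. Extracting $p$-th roots, we obtain a polynomial
$$h=x_i^r-b-cx_1^r,\qquad \ord_\xi h\geq r,$$
where $r\geq p$ is a power of $p$, and $b$, $c$ are not both in $k^p$. Choose $D$ with $(Db,Dc)\neq(0,0)$. Then $Db+(Dc)x_1^r$ has order $\geq r-1\geq1$ at $\xi$. Hence $Dc\neq0$, the element $a=x_1(\xi)^r$ lies in $k$, and $\ord_\xi(x_1^r-a)\geq r-1$.

Since $x_1(\xi)\notin k$, we have $a\notin k^r$. So (\ref{root}) gives $r-1\leq r/p$, that is, $r=p=2$. Now $h\in\mm_\xi^2$ implies that $D'b=aD'c$ for every $D'\in\Der(k)$. Every derivation that kills $c$ thus kills $b$, so $b\in k^2(c)$. Write $b=\beta^2+\gamma^2c$. Then $Db=\gamma^2Dc$, so $a=\gamma^2$, a contradiction.
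\end{proof}

\section{On Diff-algebras and quadratic transforms}

\begin{parrafo}\label{setting}
Let $(A,\mm,k)$ be a Noetherian local ring which is not regular. Let $H_A(d)=\dim_k\mm^d/\mm^{d+1}$ be its Hilbert function. Write $\gr A=S/I$, where $S=\operatorname{Sym}(\mm/\mm^2)=k[X_0,\dots,X_n]$. Let $m\geq2$ be the least degree of a nonzero form in $I$, and set
$$\lambda(A)=\lambda(I_m)\leq n+1 .$$

A \emph{quadratic transform} $A\to A'$ is the local ring of the blow-up of $\mm$ at a point $\xi\in\Proj(S/I)\subset\PP^n_k$. We call it \emph{near} if $\xi$ is a closed point and $H_{A'}=H_A$. We call it \emph{rational} if $\xi$ is rational over $k$.

Completing $A$ does not change the completed local rings at the points over $\mm$. So we may assume, when convenient, that $A=R/J$, where $(R,M_R)$ is regular of dimension $n+1$ and $0\neq J\subset M_R^2$. Let $t_0,\dots,t_n$ be regular parameters lifting the $X_i$, with $X_0(\xi)\neq0$, and put $u=t_0$. Then $A'=R'/J'$, where $R'$ is the quadratic transform of $R$ at $\xi$ and $J'$ is the saturation of $JR'$ with respect to $u$. Moreover $R'/uR'=\calo_\xi$, and the image of $J'$ in this ring is the ideal defined by $I$.

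For a near transform we have $\gr A'=k'[U,Y_1,\dots,Y_n]/I'$, where $U$ is the initial form of $u$. The least degree of a nonzero form in $I'$ is again $m$.
\end{parrafo}

We need three published results.

\begin{theorem}\label{known}
1) {\rm(Bennett, Hironaka, Singh \cite{Si}; see \cite[Ch.~3]{CJS}.)} If $\xi$ is a closed point, then $H_{A'}(d)\leq H_A(d)$ for all $d$.

2) {\rm(\cite{AP}; see \cite[Ch.~2]{CJS}.)} A pointwise non-increasing sequence of Hilbert functions of Noetherian local rings is eventually constant.

3) {\rm(Hironaka \cite[Theorems III and IV]{H70a}, \cite{H70b}.)} If $A\to A'$ is near, then $I$ is generated by forms that lie in the algebra $\calh$ of the point $\xi$.
\end{theorem}

\begin{proposition}\label{monotone}
If $A\to A'$ is near, then
$$\lambda(A)\leq\lambda(I_m^*)\leq\lambda(A').$$
The second inequality is strict if $U\in G(I'_m)$.
\end{proposition}

\begin{proof}
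Let $F\in I_m$ be the initial form of $f\in J$. Then $f/u^m$ lies in $J'$, so it has order at least $m$. Its class in degree $m$ is an element of $I'_m$ whose restriction to $U=0$ is $F^*$. Restriction to $U=0$ commutes with the operators $\Delta_Y^\beta$. Hence the image of $G(I'_m)_1$ under this restriction contains $G(I_m^*)_1$. This gives the second inequality, and its strictness when $U\in G(I'_m)$. The first inequality is Lemma \ref{initial}.
\end{proof}

\begin{definition}
A quadratic transform $A\to A'$ is \emph{stationary} if it is near and $\lambda(A')=\lambda(A)$. It is \emph{isolated} if $A'_Q$ is regular for every non-maximal prime $Q$ containing $u$.
\end{definition}

For a stationary transform, Proposition \ref{key} applies to $M=I_m$.

\begin{parrafo}
There is a smallest subspace $L\subset S_1$ such that $I$ is generated by $I\cap k[L]$. Its annihilator $\Dir(A)\subset k^{n+1}$ is the \emph{directrix}. Set $e(A)=\dim\Dir(A)$.
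\end{parrafo}

\begin{lemma}\label{dir}
Let $A\to A'$ be near and rational, say $\xi=(1:0:\dots:0)$, and identify $Y_i$ with $X_i$ for $i\geq1$. Then $\xi\in\PP(\Dir(A))$, and
$$\Dir(A')\cap\{U=0\}\subset\Dir(A)\cap\{X_0=0\}.$$
In particular $e(A')\leq e(A)$.
\end{lemma}

\begin{proof}
Here $\calh=k[X_1,\dots,X_n]$. By Theorem \ref{known}, 3), we have $I=\bar IS$ for a homogeneous ideal $\bar I$ of $\calh$. So $\xi\in\PP(\Dir(A))$ and $\gr(A'/uA')=\calh/\bar I$.

Let $\mm'$ be the maximal ideal of $A'$. Multiplication by $u$, from $A'/\mm'^d$ to $A'/\mm'^{d+1}$, shows that
$$H_A(d)=\operatorname{length}A'/(u,\mm'^{d+1})=H_{A'}(d)+\operatorname{length}\frac{(\mm'^{d+1}:u)}{\mm'^d}.$$
Thus $(\mm'^{d+1}:u)=\mm'^d$ for all $d$, and $\gr(A'/uA')=\gr(A')/(U)$. In other words, $I'$ restricts to $\bar I$ on $U=0$.

Let $w\in\Dir(A')$ satisfy $U(w)=0$. By restricting generators of $I'$ we see that $\bar I$ is generated by polynomials in linear forms vanishing at $w$. Hence $w\in\Dir(A)$.
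\end{proof}

\begin{remark}
Near points outside the directrix do occur among isolated singularities. Take $k=\mathbb F_2(a,b)$, and add a term to Hironaka's quadric:
$$f=t_3^2+at_1^2+bt_2^2+abt_0^2+t_0^5 .$$
The derivatives with respect to $t_0$, $a$ and $b$ show that the origin is an isolated singular point. Its directrix is zero. In the chart $u=t_0$ the strict transform is
$$(x_3+x_1x_2)^2+(a+x_2^2)(b+x_1^2)+u^3 .$$
It has an isolated double point, with residue field $k(\sqrt a,\sqrt b)$. This transform is near and isolated. It is not stationary, since $\lambda$ passes from $0$ to $2$.
\end{remark}

\section{Diff-algebras and the singular locus of the blow-up}

We keep the notation of \ref{setting}.

\begin{definition}
A \emph{double subspace} for $A\to A'$ is a set $N=V(\cals)\subset\PP^n_k$, defined by additive forms and containing $\xi$, such that:

i) $I$ has order at least $2$ at every point of $N$;

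ii) $I\otimes\bar k$ is invariant under translation by every $\bar k$-point of the affine cone over $N$.
\end{definition}

For example, $\PP(\Dir(A))$ is a double subspace whenever it contains $\xi$.

\begin{proposition}\label{existence}
Let $A\to A'$ be stationary.

A) There is a double subspace $V(\cals)$ such that $\ord_\xi\sigma>\frac12\deg\sigma$ for all $\sigma\in\cals$.

B) If $I$ is principal, there is a double subspace $V(\cals)$ such that $\cals\subset\calh$, and such that $\cals$ contains a set of generators of $G(I_m)$.
\end{proposition}

\begin{proof}
A) By Theorem \ref{known}, 3), the ideal $I$ has homogeneous generators $F_j\in\calh$, of degrees $m_j\geq2$. Since $\calh$ is generated by additive forms, we can write
$$F_j=\sigma_j+P_j,\qquad P_j\in(\calh_+)^2,$$
where $\sigma_j\in\calh$ is zero or additive of degree $m_j$.

If $m_j\geq3$, then $\ord_\xi D\sigma_j\geq m_j-1>m_j/2$ for all $D\in\Der(k)$. If $m_j=2$, then $F_j\in I_m$. In this case we carry out the decomposition inside $G(I_m)$, with the generators of Proposition \ref{key}. Then $D\sigma_j\in\calh$ for all $D$.

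Let $\cals$ consist of all additive forms in $\calh$ and all the forms $D\sigma_j$. The required inequalities hold, so in particular $\xi\in V(\cals)$. Along $V(\cals)$ each $P_j$ has order at least $2$, and so does each $\sigma_j$, by \ref{der}. This is condition i). Translation by a zero of an additive form fixes that form. So the translations in ii) fix $\calh$, and hence every $F_j$.

B) Let $\cals$ consist of the generators of $G(I_m)$ given by Proposition \ref{key}, together with the forms $D\sigma$ for those generators $\sigma$ of degree $>1$. Then $\cals\subset\calh$. The generator of $I$ lies in $G(I_m)$, so i) and ii) follow as in A).
\end{proof}

\begin{proposition}\label{singular}
Let $A\to A'$ be near, and let $N$ be a double subspace. Then $A'$ has a prime $Q$ containing $u$ such that $A'_Q$ is not regular and
$$\dim A'/Q\geq\begin{cases}\dim N&\text{if $I$ is not principal,}\\ \dim N-1&\text{if $I$ is principal.}\end{cases}$$
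\end{proposition}

\begin{proof}
We may assume that $A=R/J$ with $R$ complete. For a point $\eta\in N$ in the chart $X_0\neq0$, let $(R_\eta,M_\eta)$ be the local ring at $\eta$ of the blow-up of $R$. Let $J_\eta\subset R_\eta$ be the strict transform of $J$. By i),
$$J_\eta\subset M_\eta^2+uR_\eta .$$

Suppose that $I$ is not principal. By ii), it is not locally principal at any geometric point of the cone over $N$. The locus where an ideal is locally principal is open, so $I$ is not principal at the generic point $\eta$ of $N$. Hence $J_\eta$ is not principal. If $R_\eta/J_\eta$ were regular, $J_\eta$ would be generated by part of a regular system of parameters. The inclusion above allows at most one such parameter, which is a contradiction. So we can take $Q=\eta$.

Suppose now that $I=(F)$, so that $J=(f)$. Put $f'=f/u^m$.

\emph{Claim.} There is a polynomial $\theta\in k[x_1,\dots,x_n]$ such that, for every $\eta$ as above, $f'\in M_\eta^2$ if and only if $\theta(\eta)=0$.

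Granting this, $\theta$ vanishes at $\xi$. We take for $Q$ the generic point of a component of $N\cap V(\theta)$ through $\xi$.

To prove the claim, choose a local homomorphism $C\to R$ inducing the identity on residue fields. Here $C=k$ if $k$ has characteristic zero, and $C$ is a Cohen ring of $k$ otherwise. Expanding $f$ up to degree $m+1$, with coefficients in $C$, gives
$$f'\equiv\tilde F(x)+u\,\tilde P(x)\pmod{u^2}.$$
Here $\tilde F,\tilde P\in C[x]$, and $\tilde F$ lifts $F/X_0^m$. Let $\mathfrak q$ be the maximal ideal of the local ring of $C[x]$ at $\eta$. In characteristic zero, i) says that $\tilde F\in\mathfrak q^2$, and we take $\theta=\tilde P$.

In residue characteristic $p$, condition i) gives only $\tilde F\equiv ph\pmod{\mathfrak q^2}$, where $h$ depends on $\eta$. Since $p\in M_R$, we have $p\equiv u\,g(x)\pmod{u^2}$ for a fixed $g\in C[x]$. Therefore
$$f'\equiv u\,(gh+\tilde P)\pmod{M_\eta^2}.$$
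We recover $h(\eta)^p$ by means of a $p$-derivation, as in \cite{DGJ}. Let $\varphi$ be a lift of Frobenius to $C[x]$, and set $\delta(a)=(\varphi(a)-a^p)/p$. Both maps extend to the localization at $\eta$. For $a,b\in\mathfrak q$ we have
$$\delta(a+b)\equiv\delta(a)+\delta(b)\pmod{\mathfrak q},$$
$$\delta(ab)=a^p\delta(b)+b^p\delta(a)+p\,\delta(a)\delta(b)\in\mathfrak q .$$
Also $\delta(ph)=\varphi(h)-p^{p-1}h^p\equiv h^p\pmod{\mathfrak q}$. Hence $\delta(\tilde F)\equiv h^p\pmod{\mathfrak q}$. Let $\theta$ be the reduction modulo $p$ of $g^p\delta(\tilde F)+\tilde P^p$. It does not depend on $\eta$, and $\theta(\eta)=(gh+\tilde P)(\eta)^p$. Since $u\notin M_\eta^2$, the claim follows.
\end{proof}

\begin{parrafo}\label{phi}
One case needs a closer look. Suppose that $J=(f)$, that $e(A)=2$, and that $\xi$ lies on the line $\PP(\Dir(A))$.

Choose regular parameters $t_0,t_1,z_2,\dots,z_n$ of $R$, with $X_0(\xi)\neq0$, such that the initial forms $Z_j$ of the $z_j$ define the directrix. We then say that $z=(z_2,\dots,z_n)$ is \emph{adapted}. The initial form of $f$ is a polynomial $F(Z)$, and
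$$f=\tilde F(z)+f_1,\qquad f_1\in M_R^{m+1},$$
where $\tilde F$ is a form of degree $m$ with coefficients in $R$.

Let $\Phi\in k[X_0,X_1]$ be the class in degree $m+1$ of $f$ modulo $(z)$. It is the restriction to $\Dir(A)$ of the class of $f_1$. It does not depend on the adapted system $z$. Indeed, modulo another adapted system the $z_j$ have order at least $2$, so $\tilde F(z)$ has order at least $2m\geq m+2$.

Put $z'=z/u$ and $f'=f/u^m$. Then
\begin{equation}\label{transform}
f'=\tilde F(z')+u\psi,\qquad \psi\equiv\Phi(1,x_1)\pmod{(u,z')} .
\end{equation}
Let $\mu$ be the order of $\Phi$ at the point $\xi$ of the line.
\end{parrafo}

\begin{lemma}\label{mu}
In the situation of \ref{phi}, assume that $A\to A'$ is stationary and isolated. Then $\Phi\neq0$, $\mu\in\{m,m+1\}$, and $\xi$ is rational.
\end{lemma}

\begin{proof}
If $\Phi=0$, then $f'\in(u,z')^2$, and the transform is not isolated. So $\Phi\neq0$.

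Complete $u,z'$ to regular parameters $u,v,z'$ of $R'$. By (\ref{transform}),
$$f'\equiv c\,uv^\mu\pmod{(u^2,z')}$$
with $c$ a unit. Since $f'$ has order $m$, we get $\mu\geq m-1$.

Suppose that $\mu=m-1$. Then the initial form $F'$ of $f'$ contains the monomial $UV^{m-1}$. Its restriction to $U=0$ is $F(Z)$, which does not involve $V$. So $\Delta_V^{m-1}(F')$ is a nonzero multiple of $U$. By Proposition \ref{monotone} the transform is not stationary, a contradiction.

Thus $\mu\geq m$. Finally $\mu\,[k':k]\leq m+1<2m$, so $k'=k$.
\end{proof}

\begin{theorem}\label{rational}
Let $A\to A'$ be stationary and isolated. Then it is rational. Moreover, either $e(A)=1$, or $I$ is principal and $e(A)=2$.
\end{theorem}

\begin{proof}
We may assume that $A=R/J$. Suppose that $I$ is not principal. By Proposition \ref{singular}, every double subspace is a point. Proposition \ref{existence}, A) and Lemma \ref{small}, 1) show that $\xi$ is rational. By Lemma \ref{dir}, $\PP(\Dir(A))$ is then a double subspace, so $e(A)=1$.

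Suppose that $I$ is principal. Now every double subspace has dimension at most one. We claim that $\xi\in\PP(\Dir(A))$. If $\xi$ is rational, this is Lemma \ref{dir}. Otherwise, let $N$ be given by Proposition \ref{existence}, B). By Lemma \ref{small}, it is a line defined by linear equations over $k$. An additive form vanishing on this line is a polynomial in those equations. This applies to the generators of $G(I_m)$, so $N\subset\PP(\Dir(A))$, and the claim holds.

Thus $\PP(\Dir(A))$ is a double subspace, and $e(A)\in\{1,2\}$. If $e(A)=1$, then $\xi$ is rational. If $e(A)=2$, apply Lemma \ref{mu}.
\end{proof}

\section{On sequences of isolated singularities}

\begin{parrafo}
A Noetherian local ring is an \emph{isolated singularity} if it is not regular, while its localizations at all non-maximal primes are regular.

Let $A\to A'\to A''$ be quadratic transforms, with $\mm A'=uA'$. The second one is \emph{free} if $u$ also generates $\mm'A''$. Equivalently, the point that defines it does not lie on the hyperplane $U=0$.
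\end{parrafo}

\begin{proposition}\label{free}
In an infinite sequence $A_0\to A_1\to\cdots$ of stationary isolated quadratic transforms, all but finitely many are free.
\end{proposition}

\begin{proof}
After completing $A_0$, we may assume that $A_i=R_i/J_i$, where the $R_i$ are successive quadratic transforms of a regular local ring. All the transforms are rational, by Theorem \ref{rational}. By Lemma \ref{dir} we may assume that $e(A_i)$ is constant, equal to $1$ or $2$. Let $\xi_i\in\PP(\Dir(A_i))$ be the point that defines $A_{i+1}$.

If $e(A_i)=1$, then Lemma \ref{dir} shows that $\Dir(A_{i+1})$ meets $U=0$ only at the origin. So $A_{i+1}\to A_{i+2}$ is free.

Assume that $e(A_i)=2$. Then the $J_i$ are principal, generated by the successive strict transforms of one equation. By \ref{phi} and Lemma \ref{mu} we have nonzero binary forms $\Phi_i$ of degree $m+1$, with orders $\mu_i\in\{m,m+1\}$ at $\xi_i$.

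Fix $i$, and use the notation of \ref{phi} for $A_i\to A_{i+1}$. Take $\xi_i=(1:0:\dots:0)$ and $v=t_1/u$. By Lemma \ref{dir}, the plane $\Dir(A_{i+1})$ meets $U=0$ in the $V$-axis. So it has equations $Z_j=a_jU$, with $a_j\in k$. Replace $z_j$ by $z_j-\tilde a_jt_0^2$, where $\tilde a_j\in R_i$ lifts $a_j$. Then $z$ is still adapted for $A_i$, and $z'$ is adapted for $A_{i+1}$. Now (\ref{transform}) gives
\begin{equation}\label{next}
\Phi_{i+1}=U\cdot\Psi(U,V),\qquad\text{and}\qquad \Psi(0,V)\neq0\ \text{ if }\mu_i=m .
\end{equation}

Suppose that $\mu_i=m$. Then $U=0$ is a simple root of $\Phi_{i+1}$. Since $\mu_{i+1}\geq m\geq2$, the point $\xi_{i+1}$ is a different root. So $A_{i+1}\to A_{i+2}$ is free and $\mu_{i+1}=m$. By induction, all later transforms are free.

It remains to exclude the possibility that $\mu_i=m+1$ for all $i$. In that case every $\Phi_i$ has a single root. By (\ref{next}), $\xi_{i+1}$ is the point $U=0$. So $R_{i+2}$ has regular parameters $v$, $u''=u/v$ and $z''=z'/v$. The element $f''=f'/v^m$ satisfies
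$$v^m\bigl(f''-\tilde F(z'')\bigr)=u''v\psi ,$$
and therefore
\begin{equation}\label{old}
f''\equiv\tilde F(z'')\pmod{u''} .
\end{equation}
As before, $\Dir(A_{i+2})$ has equations $Z_j=b_jV$, and so the initial form of $f''$ is $F(Z-bV)$. By (\ref{old}) this form equals $F(Z)$. Since $F$ cannot be written in fewer linear forms, we get $b=0$. Thus $z''$ is adapted.

Modulo $z''$, the element $f''$ is divisible by $u''$, by (\ref{old}). It is also divisible by $v$, by (\ref{transform}) applied to $A_{i+1}\to A_{i+2}$. So $\Phi_{i+2}$ has two distinct roots, a contradiction.
\end{proof}

The last step below, the passage from free points to a formal curve, is classical; compare the fundamental sequences of \cite{CJS}.

\begin{theorem}[Main Theorem]\label{main}
Let $A_0\to A_1\to A_2\to\cdots$ be an infinite sequence of quadratic transforms of Noetherian local rings. Assume that every $A_i$ is an isolated singularity. Then, for all large $i$, the completion $\hat A_i$ has a prime $P$ such that $\hat A_i/P$ is a discrete valuation ring and $(\hat A_i)_P$ is not regular.

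In particular, no such sequence exists if $A_0$ is quasi-excellent.
\end{theorem}

\begin{proof}
Let $k_i$ be the residue field of $A_i$. By the dimension inequality,
$$\dim A_{i+1}+\operatorname{tr.deg}(k_{i+1}/k_i)\leq\dim A_i .$$
So, after dropping finitely many terms, all the transforms are taken at closed points. By Theorem \ref{known}, 1) and 2), we may assume that they are near. By Proposition \ref{monotone} the bounded sequence $\lambda(A_i)$ is then non-decreasing, so we may assume that they are stationary. They are isolated by hypothesis.

By Theorem \ref{rational} and Proposition \ref{free}, we may finally assume that they are rational, and that one element $u\in A_0$ generates $\mm_iA_{i+1}$ for all $i$. These properties persist if more terms are dropped. So it suffices to find $P$ for $i=0$.

Write $\hat A_0=R_0/J_0$ as in \ref{setting}, with $R_0$ complete, and lift $u$ to $R_0$. Let $R_i$ be the corresponding quadratic transforms, and $J_i$ the strict transforms of $J_0$. The ring $R_i$ has regular parameters $u,y^{(i)}_1,\dots,y^{(i)}_n$, where
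$$y^{(i)}_j=y_j^{(i-1)}/u-a_{ij},\qquad a_{ij}\in R_0 .$$
Set $y_j=y_j^{(0)}-\sum_{i\geq1}a_{ij}u^i\in R_0$. Then $u,y_1/u^r,\dots,y_n/u^r$ are regular parameters of $R_r$, for every $r\geq0$. For $r\geq1$ the classes of the $y_j/u^r$ in $R_r/uR_r$ are algebraically independent over $k_0$. So the $u$-adic valuation of $R_r$ restricts on $R_0$ to the monomial valuation that gives $u$ weight $1$ and each $y_j$ weight $r$.

The embedding dimension is constant, so every element of $J_i$ has order at least $2$. Hence $u^{-2}J_i\subset J_{i+1}$, and $J_0\subset u^{2r}R_r$. It follows that
$$J_0\subset(y_1,\dots,y_n,u^r)^2\subset(y_1,\dots,y_n)^2+(u^r)\qquad\text{for all }r\geq1 .$$
By Krull's intersection theorem, $J_0\subset(y_1,\dots,y_n)^2$. Since $J_0\neq0$, the prime $P=(y_1,\dots,y_n)/J_0$ has the required properties.

If $A_0$ is quasi-excellent, then so is each $A_i$, and $A_i\to\hat A_i$ is a regular homomorphism. The non-maximal prime $P$ lies over a non-maximal prime of $A_i$, at which $A_i$ is regular. So $(\hat A_i)_P$ is regular, a contradiction.
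\end{proof}

\begin{remark}
Neither hypothesis can be removed from the last assertion. The origin of the surface $x^2=y^2z$ is not an isolated singular point, and it reappears on its own blow-up. A one-dimensional Noetherian local domain whose normalization is not finite has an infinite sequence of singular quadratic transforms.
\end{remark}

\section{Further applications}

In this section $\Sing(X)$ denotes the non-regular locus of a Noetherian quasi-excellent scheme $X$. It is a closed set. By an isolated point of $\Sing(X)$ we mean a closed point that is one of its irreducible components.

\begin{corollary}
Set $X_0=X$, and let $X_{i+1}\to X_i$ be the blow-up of all the isolated points of $\Sing(X_i)$. Then, for some $r$, $\Sing(X_r)$ has no isolated points. In particular, if every $\Sing(X_i)$ has dimension at most zero, then $X_r$ is regular.
\end{corollary}

\begin{proof}
Each $\Sing(X_i)$ has finitely many isolated points, and those of $\Sing(X_{i+1})$ lie over those of $\Sing(X_i)$. If there were such points for every $i$, K\"onig's lemma would give an infinite chain of them. This contradicts Theorem \ref{main}.
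\end{proof}

Because imperfect residue fields are allowed, the Main Theorem applies at generic points. It therefore gives information on non-isolated singularities, already for varieties over an algebraically closed field.

\begin{corollary}
Let $X_0\leftarrow X_1\leftarrow\cdots$ be a sequence of blow-ups with reduced centers $Y_i\subset\Sing(X_i)$. Let $T_i$ be an irreducible component of $\Sing(X_i)$, and assume that $T_{i+1}$ dominates $T_i$ for all $i$. Then $T_i\subset Y_i$ for only finitely many $i$.
\end{corollary}

\begin{proof}
The local ring $A_i$ of $X_i$ at the generic point of $T_i$ is an isolated singularity. The map $A_i\to A_{i+1}$ is a quadratic transform if $T_i\subset Y_i$, and an isomorphism otherwise. Apply Theorem \ref{main}.
\end{proof}

For instance, let $f=0$ be a hypersurface of maximal multiplicity two in a regular excellent scheme $V$. Its singular locus is that of the Rees algebra $\calo_V[fW^2]$, and this remains true after permissible blow-ups. So no sequence of transformations of this algebra can blow up infinitely many components of the singular loci, each dominating the previous one. This includes characteristic two, where hypersurfaces of maximal contact may not exist.

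For hypersurfaces, the number of extensions of the residue field has a uniform bound.

\begin{corollary}
Let $A_0\to\dots\to A_r$ be quadratic transforms at closed points, where every $A_i$ is an isolated singularity. Assume that $A_0$ is a hypersurface of dimension $n$ and multiplicity $m$. Then fewer than $(m-1)(n+2)$ of these transforms extend the residue field.
\end{corollary}

\begin{proof}
By Theorem \ref{rational}, such a transform is not stationary. So it lowers the multiplicity, or it preserves the multiplicity and raises $\lambda$. The multiplicity stays between $2$ and $m$, and $\lambda$ stays between $0$ and $n+1$.
\end{proof}

Mizutani proved in \cite{Mi} that if $\calh$ is not generated by linear forms, then the affine scheme $V(\calh_+)$ has dimension at least $2p-1$. This is why near points lie on the directrix when $\dim A\leq2p-2$. For stationary transforms of hypersurfaces, only the dimension of the singular locus matters.

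\begin{theorem}
Let $A$ be a hypersurface singularity of any dimension, with residue characteristic $p>0$, and let $A\to A'$ be stationary. If the non-regular locus of $\Spec A'$ has dimension at most $2p-4$, then $\xi\in\PP(\Dir(A))$.
\end{theorem}

\begin{proof}
Suppose that $\xi\notin\PP(\Dir(A))$. The generator of $I$ lies in $\calh$, so $\calh$ is not generated by linear forms. The double subspace of Proposition \ref{existence}, B) contains the zero set of $\calh_+$ in $\PP^n_k$. By Mizutani's theorem it has dimension at least $2p-2$. By Proposition \ref{singular}, the non-regular locus of $\Spec A'$ has dimension at least $2p-3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} M. Aschenbrenner and W. Y. Pong, `Orderings of monomial ideals', \emph{Fund. Math.} 181 (2004), 27--74.

\bibitem{CCS} C. Camacho, F. Cano and P. Sad, `Absolutely isolated singularities of holomorphic vector fields', \emph{Invent. Math.} 98 (1989), 351--369.

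\bibitem{CJS} V. Cossart, U. Jannsen and S. Saito, \emph{Desingularization: Invariants and Strategy. Application to Dimension 2}, Lecture Notes in Math. 2270, Springer (2020).

\bibitem{CP} V. Cossart and O. Piltant, `Resolution of singularities of arithmetical threefolds', \emph{J. Algebra} 529 (2019), 268--535.

\bibitem{CPS} V. Cossart, O. Piltant and B. Schober, `Fa\^{\i}te du c\^one tangent \`a une singularit\'e: un th\'eor\`eme oubli\'e', \emph{C. R. Math. Acad. Sci. Paris} 355 (2017), 455--459.

\bibitem{DGJ} A. De Stefani, E. Grifo and J. Jeffries, `A Zariski--Nagata theorem for smooth $\mathbb Z$-algebras', \emph{J. Reine Angew. Math.} 761 (2020), 123--140.

\bibitem{Di} B. Dietel, \emph{A refinement of Hironaka's additive group schemes for an extended invariant}, Thesis, Universit\"at Regensburg (2015).

\bibitem{Gi} J. Giraud, `Contact maximal en caract\'eristique positive', \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 8 (1975), 201--234.

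\bibitem{HP} H. Hauser and S. Perlega, `Cycles of singularities appearing in the resolution problem in positive characteristic', \emph{J. Algebraic Geom.} 28 (2019), 391--403.

\bibitem{H64} H. Hironaka, `Resolution of singularities of an algebraic variety over a field of characteristic zero I, II', \emph{Ann. of Math.} 79 (1964), 109--326.

\bibitem{H70a} H. Hironaka, `Certain numerical characters of singularities', \emph{J. Math. Kyoto Univ.} 10 (1970), 151--187.

\bibitem{H70b} H. Hironaka, `Additive groups associated with points of a projective space', \emph{Ann. of Math.} 92 (1970), 327--334.

\bibitem{Ka} H. Kawanoue, `Toward resolution of singularities over a field of positive characteristic, Part I', \emph{Publ. RIMS} 43 (2007), 819--909.

\bibitem{Ki} D. Kirby, `The structure of an isolated multiple point of a surface I--III', \emph{Proc. London Math. Soc.} (3) 6 (1956) and 7 (1957).

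\bibitem{Mi} H. Mizutani, `Hironaka's additive group schemes', \emph{Nagoya Math. J.} 52 (1973), 85--95.

\bibitem{JS} `Report on the first Jane Street Math+AI Workshop', arXiv:2612.50916.

\bibitem{Si} B. Singh, `Effect of a permissible blowing-up on the local Hilbert functions', \emph{Invent. Math.} 26 (1974), 201--212.

\bibitem{V} O. Villamayor U., `Rees algebras on smooth schemes: integral closure and higher differential operator', arXiv preprint (2006).

\bibitem{Zh} B. Zhang, `Categorical motivic integration', arXiv:2612.26371.

\end{thebibliography}
\end{document}
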